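\documentclass[12pt, a4paper]{amsart}
\usepackage{fullpage, amsmath, amsfonts, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfP}{\mathfrak{P}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lr}{\mathcal{L}_{\rm ring}}
\newcommand{\ee}{\mathbf{e}}

\begin{document}

\title{The $p$-Pythagoras number of finitely generated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

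\begin{abstract}
We show that the $p$-Pythagoras number of a field is bounded in terms of $p$ and its transcendence degree over $\Q$. We deduce that in finite transcendence degree quantification over $p$-adic closures is existentially definable, and we extend the $p$-adic denseness theorem for models of the theory of algebraic fields to this setting.
\end{abstract}

\section{Introduction}

An element of a field $F$ of characteristic zero is non-negative in every real closure precisely if it is a sum of squares. By work of Kochen and Roquette \cite[\S6]{PR}, it is integral in every $p$-adic closure of $p$-rank $1$ precisely if it has the form $a/(1+pb)$, with $a$ and $b$ in the ring generated by the values of the Kochen operator
$$
 \frac1p\cdot\frac{X^p-X}{(X^p-X)^2-1}.
$$
Neither description is first-order as it stands, because the expressions can be arbitrarily long. The Pythagoras number and the $p$-Pythagoras number $\pi_p(F)$ measure the length that is needed. When they are finite, the theory of $F$ can speak about the closures of $F$. This is how Anscombe, Dittmann and Fehm \cite{ADF} prove that all models of the theory of algebraic fields are dense in their real and $p$-adic closures.

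For squares, Siegel's bound for number fields has been extended to all finitely generated fields: the Pythagoras number is bounded in terms of the transcendence degree over $\Q$, see \cite{CTJ,Jannsen}. In the $p$-adic case, finiteness was proven for pseudo $p$-adically closed fields by Grob \cite{Grob}, see also \cite{Fehm}, and a uniform bound for number fields was obtained in \cite{Siegel} from class field theory. To our knowledge, finiteness was open already for $\Q(X)$. We prove it in every finite transcendence degree:

\begin{Theorem}\label{thm:intro}
For every prime number $p$ and every $n$ there exists $N$ such that $\pi_p(F)\leq N$ for all fields $F$ of transcendence degree at most $n$ over $\Q$. In particular, a single existential formula in the language of rings defines the ring of totally $p$-integral elements in all these fields.
\end{Theorem}

The same holds in higher $p$-rank (Theorem \ref{thm:main}). Geometrically, the theorem provides one $\Q$-variety without $\Q_p$-points that receives a rational map from every irreducible $\Q$-variety of dimension at most $n$ without $\Q_p$-points (Corollary \ref{cor:variety}). Our bound depends on $n$, and we do not decide whether some field has infinite $p$-Pythagoras number \cite[Question 2.6]{Siegel}.

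Let $\mcF_n$ be the class of fields of transcendence degree at most $n$ over $\Q$. Theorem \ref{thm:intro} implies that truth of a given formula in all $p$-adic closures of $p$-rank $1$ is an existential condition, uniformly in $\mcF_n$ (Theorem \ref{thm:quantify}). It also settles, in finite transcendence degree, the question studied in \cite{ADF} of when denseness is elementary:

\begin{Corollary}\label{cor:intro}
If a field of finite transcendence degree over $\Q$ is dense in all its real and $p$-adic closures, then so is every field elementarily equivalent to it in the language of rings.
\end{Corollary}

For real closures, transfer can fail in infinite transcendence degree \cite[Section 7]{ADF}. A field in $\mcF_n$ need not be dense in its closures if $n>0$, but denseness always holds in at most $n+1$ stages, and this persists in non-standard models:

\begin{Theorem}\label{thm:stages}
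Let $v$ be a $p$-valuation, of any $p$-rank, on a model $F$ of the theory of $\mcF_n$. Then $v$ is the composition of valuations $v_j,\dots,v_0$ with $j\leq n$, where $v_j$ is defined on $F_j=F$ and $v_{i-1}$ on the residue field $F_{i-1}=F_iv_i$, such that each $(F_i,v_i)$ is dense in its henselization and $(F_0,v_0)$ is dense in its $p$-adic closure.
\end{Theorem}

The case $n=0$ is the $p$-adic part of \cite[Theorem 1.1]{ADF}.

The proof of Theorem \ref{thm:intro} uses analytic number theory. If the power sums $y_1^i+\dots+y_m^i$ of degree $i\leq k$ are $p$-adically integral, then so are the $y_j$, provided $k$ is large and $m$ is bounded by a fixed power of $k$. This substitute for positivity goes back to the work of Arkhipov and Karatsuba \cite{AK} on Artin's conjecture, and of Arkhipov \cite{Arkhipov} on the Hilbert--Kamke problem. To exploit it we have to solve the Hilbert--Kamke problem in $\Q[X_1,\dots,X_n]$ with a number of summands that is polynomial in $k$ and independent of the degree of the polynomials. We obtain the necessary mean value estimate from Wooley's efficient congruencing method \cite{Wooley}. The closest earlier estimate is that of Parsell, Prendiville and Wooley \cite[Theorem 2.1]{PPW}. It needs more summands than there are scalar equations, and their number grows with the degree. We replace the number of equations by the reciprocal of a log canonical threshold, which stays bounded.

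\section{Statement of general result}

We use the notation of \cite{ADF}. Fix a number field $K$, a prime $\mfp$ of $K$ above $p$, a uniformizer $t$ for $\mfp$ in the ring of integers $\mcO_K$, and $\tau=(e,f)\in\mathbb{N}^2$. For an extension $F/K$, let $\mcS_\mfp^\tau(F)$ be the set of $p$-valuations $\mfP$ of $F$ above $\mfp$ of {\bf relative type at most} $\tau$. This means that the value group has a smallest positive element $1$, that $v_\mfP(t)\leq e$, and that the residue field embeds into $\mathbb{F}_q$, where $q=|Kv_\mfp|^f$. The {\bf holomorphy domain} is
$$
 R_\mfp^\tau(F)=\bigcap_{\mfP\in\mcS_\mfp^\tau(F)}\mcO_\mfP,
$$
the empty intersection being $F$. Put
$$
 \wp(X)=X^q-X,\qquad \gamma(X)=\frac1t\Big(\frac{\wp(X)}{\wp(X)^2-1}\Big)^e,\qquad \delta(X)=\frac{X}{1+tX^{e+1}}.
$$
The values on $F$ of the {\bf Kochen operator} $\gamma$ lie in $R_\mfp^\tau(F)$. So do those of $\delta$, because $v_\mfP(x)<0$ implies $v_\mfP(tx^{e+1})\leq v_\mfP(x)$.

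In \cite[Section 2.2]{Siegel}, an increasing chain of sets $R_{\mfp,N}^\tau(F)$ is defined by bounding the complexity of expressions in the Kochen operator by $N$. The {\bf $(\mfp,\tau)$-Pythagoras number} $\pi_\mfp^\tau(F)$ is the least $N$ with $R_{\mfp,N}^\tau(F)=R_\mfp^\tau(F)$, or $\infty$ if there is none. For $K=\Q$ and $\tau=(1,1)$ this is $\pi_p(F)$. We need only the following facts from \cite[Sections 2--4]{Siegel}:
\begin{enumerate}
\item[(R1)] $R_\mfp^\tau(F)=\bigcup_N R_{\mfp,N}^\tau(F)$ for every $F/K$.
\item[(R2)] $R_{\mfp,N}^\tau(F)$ is defined by an existential $\Lr(K)$-formula independent of $F$.
\item[(R3)] $R_{\mfp,N_0}^\tau(K)=\mcO_\mfp$ for some $N_0$.
\end{enumerate}

\begin{Theorem}\label{thm:main}
For every $n$ there exists $N$ such that $\pi_\mfp^\tau(F)\leq N$ for every extension $F/K$ of transcendence degree at most $n$.
\end{Theorem}

We first bound the number of operators in an expression, and then deal with all polynomials in a given number of variables at once. Let $\omega_1,\dots,\omega_d$ be a $\Z$-basis of the fractional ideal $t^{-1}\mfp$, which lies between $\mcO_K$ and $\mcO_\mfp$, and let
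$$
 \Omega(F)=\{\omega_1,\dots,\omega_d\}\cup\gamma(F)\cup\delta(F)\subseteq R_\mfp^\tau(F).
$$

\begin{Proposition}\label{prop:few}
Let $F/K$ have transcendence degree at most $n$ and let $u\in R_\mfp^\tau(F)$. There exist $\mathbf{x}\in\Omega(F)^{d+2n+3}$ and $a,b\in\Z[\mathbf{x}]$ with $(1+tb)u=a$.
\end{Proposition}

\begin{Proposition}\label{prop:poly}
For every $n\geq1$ there is an existential $\Lr(K)$-formula $\psi_n$ such that the following holds for every extension $F/K$, every $\mathbf{x}\in F^n$ and every $u\in F$:
\begin{enumerate}
\item If $u\in\Z[\mathbf{x}]$, then $F\models\psi_n(\mathbf{x},u)$.
\item If $F\models\psi_n(\mathbf{x},u)$, $\mfP\in\mcS_\mfp^\tau(F)$ and $\mathbf{x}\in\mcO_\mfP^n$, then $u\in\mcO_\mfP$.
\end{enumerate}
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n'=d+2n+3$. Let $\varphi(u)$ say that there exist $\mathbf{x}\in\Omega(F)^{n'}$ and $a,b$ with $\psi_{n'}(\mathbf{x},a)$, $\psi_{n'}(\mathbf{x},b)$ and $(1+tb)u=a$. Then $\varphi(F)\subseteq R_\mfp^\tau(F)$ for \emph{every} $F/K$, by Proposition \ref{prop:poly}(2). By (R1), (R2) and the compactness theorem, there is $N$ with $\varphi(F)\subseteq R_{\mfp,N}^\tau(F)$ for every $F/K$. If $F/K$ has transcendence degree at most $n$, then $R_\mfp^\tau(F)\subseteq\varphi(F)$ by Propositions \ref{prop:few} and \ref{prop:poly}(1).
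\end{proof}

Proposition \ref{prop:poly} rests on a Hasse principle. Let $V_D$ be the group of polynomials in $\Z[X_1,\dots,X_n]$ of degree at most $D$ in each variable. For given $k$, put $L=V_D\oplus V_{2D}\oplus\dots\oplus V_{kD}$ and define polynomial maps $\Psi\colon V_D\to L$ and $\Phi_m\colon V_D^m\to L$ by
$$
 \Psi(y)=(y,y^2,\dots,y^k),\qquad \Phi_m(y_1,\dots,y_m)=\Psi(y_1)+\dots+\Psi(y_m).
$$
A {\bf solution} of $\Phi_m(\mathbf{y})=c$ over a field $E$ has entries in $V_D\otimes E$. It is {\bf non-singular} if the differential of $\Phi_m$ at it is surjective.

\begin{Theorem}\label{thm:Hasse}
Let $n\geq1$, $k\geq2$, $m\geq(2k)^{n+3}$ and $D\geq2k$. There exists $\ell_0$ such that for every $c\in L\otimes\Q$, if $\Phi_m(\mathbf{y})=c$ has non-singular solutions over $\R$ and over $\Q_\ell$ for all prime numbers $\ell\leq\ell_0$, then it has a solution over $\Q$.
\end{Theorem}

Section \ref{sec:few} contains the proof of Proposition \ref{prop:few}. Sections \ref{sec:mean} and \ref{sec:Hasse} prove Theorem \ref{thm:Hasse} and involve no model theory. Proposition \ref{prop:poly} is deduced in Section \ref{sec:poly}, and the applications follow in Section \ref{sec:applications}.

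\section{Bounding the number of Kochen operators}\label{sec:few}

Let $F$ and $u$ be as in Proposition \ref{prop:few}. Let $Y$ be the set of all valuations $v$ of $F$ above $\mfp$, of any kind, with $v(u)<0$. We say that $z\in F$ {\bf detects} $v\in Y$ if
$$
 v(z)\geq0\quad\text{and}\quad e\,v(\wp(z))<v(t).
$$
In that case every element of $z+t\Z$ detects $v$ as well, and $v(\gamma(z))<0$ unless $z$ is a pole of $\gamma$. Part of the next proof is Kronecker's argument for cutting out a closed set by few equations.

\begin{Lemma}\label{lem:detect}
There are $2n+2$ elements of $F$ such that each $v\in Y$ is detected by one of them.
\end{Lemma}

\begin{proof}
First, each $v\in Y$ is detected by some element. This is clear if $\wp$ does not vanish on all of $Fv$. If it does, then the interval $(0,v(t)]$ has more than $e$ elements, as $v\notin\mcS_\mfp^\tau(F)$. Hence some $z$ satisfies $0<(e+1)v(z)\leq v(t)$, and this $z$ detects $v$. Identifying valuations with their rings makes $Y$ a closed subset of $\{0,1\}^F$, and detection by $z$ is an open condition. So finitely many elements $z_1,\dots,z_M$ suffice.

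Let $\mcX$ be the reduced closure of the image of ${\rm Spec}\,F$ in $(\mathbb{P}^1_{\mcO_\mfp})^{2M}$, under the map with coordinates $z_i$ and $\wp(z_i)^e/t$. This is an integral scheme, flat and projective over $\mcO_\mfp$, with function field contained in $F$. Its special fibre $\mcX_0$ has dimension at most $n$, and each $v\in Y$ has a centre on $\mcX_0$. For $\xi\in\mcX$ and each of the coordinates $h$, either $h\in\mcO_\xi$ or $h^{-1}\in\mfm_\xi$. Let $\Xi$ be the finite set of closed points of $\mcX_0$ whose residue field embeds into $\mathbb{F}_q$.

Let $Z$ be a non-empty closed subset of $\mcX_0\setminus\Xi$. Its generic points lie in a common affine open subset of $\mcX$. The Chinese remainder theorem in their semilocal ring gives a function $z$ such that $z$ is regular and $\wp(z)$ is invertible at each of them, hence on a dense open subset of $Z$. This $z$ detects every $v\in Y$ centred in that subset. By induction on the dimension, $n+1$ elements detect all $v\in Y$ centred outside $\Xi$.

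Now let $\xi\in\Xi$ be the centre of some $v\in Y$. Choose $z_i$ detecting $v$ and put $\pi_\xi=\wp(z_i)\neq0$. Then $z_i\in\mcO_\xi$, so $\pi_\xi\in\mfm_\xi$, and moreover $t/\pi_\xi^e\in\mfm_\xi$. As $\mcO_\xi/\pi_\xi\mcO_\xi$ has dimension at most $n$, the element $\pi_\xi$ lies in an $\mfm_\xi$-primary ideal $I_\xi$ with $n+1$ generators. Choose $z_0',\dots,z_n'$ congruent to these generators modulo $\mfm_\xi I_\xi$, simultaneously for all such $\xi$. By Nakayama's lemma they generate each $I_\xi$. Hence for every $v'\in Y$ centred at $\xi$ there is $j$ with $0<v'(z_j')\leq v'(\pi_\xi)$. Since $v'(\wp(z_j'))=v'(z_j')$ and $e\,v'(\pi_\xi)<v'(t)$, the element $z_j'$ detects $v'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:few}]
After adding multiples of $t$, the elements from Lemma \ref{lem:detect} are not poles of $\gamma$. Let $A$ be the ring generated by their images under $\gamma$ and by $\omega_1,\dots,\omega_d$. If $t^{-1}\in A$, take $a=0$ and $b=-t^{-1}$. Otherwise let $B=(1+tA)^{-1}A$, a ring with $t$ in its Jacobson radical.

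Let $v$ be a valuation of $F$ that is non-negative on $B$ and centred on a maximal ideal of $B$. Then $v(t)>0$, so $v$ lies above $\mfp$, as $\mcO_K\subseteq A$ and $\mfp\subseteq tA$. None of the chosen elements detects $v$, so $v(u)\geq0$. Thus $u$ is integral over $B$ by \cite[Theorem 3.1.3]{EP}. It follows that $t$ lies in the Jacobson radical of the finite $B$-algebra $B[u]$, so $\delta(u)\in u+tB[u]$. By Nakayama's lemma $B[u]=B[\delta(u)]$. Hence $u=a/(1+tb)$ with $a\in A[\delta(u)]$ and $b\in A$.
\end{proof}

\section{A mean value theorem for polynomial rings}\label{sec:mean}

In this section and the next we fix $n\geq1$, $k\geq2$ and $D\geq2k$. Implied constants may depend on all three. What matters is that the numbers
$$
 w_0=k(2k-1)^n,\qquad w=kw_0,\qquad s=(k+1)w
$$
do not depend on $D$. Note that $2s<(2k)^{n+3}$.

Using monomial bases we identify $V_D=\Z^r$ and $L=\Z^{r'}$. For a scalar $\lambda$, let $[\lambda]$ be the linear map that multiplies the $i$-th summand of $L$ by $\lambda^i$. Its determinant is $\lambda^\kappa$, where $\kappa=\sum_{i=1}^k i(iD+1)^n$. By the binomial theorem,
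\begin{equation}\label{eq:invariance}
 \Psi(\eta+\lambda y)=\Psi(\eta)+U_\eta[\lambda]\Psi(y)\qquad(\eta\in V_D),
\end{equation}
where $U_\eta$ is a unipotent automorphism of $L$.

We start with a local estimate. Degenerating to a monomial in order to control singularities uniformly is a technique we take from Aizenbud and Avni \cite{AA}.

\begin{Lemma}\label{lem:minor}
The Jacobian matrix of $\Phi_{w_0}$ has a non-zero $r'\times r'$ minor $\Delta$ such that $|\Delta|_2^{-1/k}$ is integrable on $\Z_2^{rw_0}$.
\end{Lemma}

\begin{proof}
Index the $w_0$ arguments of $\Phi_{w_0}$ by the pairs $(i,\rho)$ with $1\leq i\leq k$ and $\rho\in\{1-k,\dots,k-1\}^n$, and write them as $\sum_\nu y_{i,\rho,\nu}X^\nu$. The rows of the Jacobian matrix are indexed by the pairs $(i,\beta)$ with $1\leq i\leq k$ and $\beta\in\{0,\dots,iD\}^n$. For each row write $\beta=i\nu+\rho$, where $\nu$ arises by rounding each coordinate of $\beta/i$ down if it is at most $D/2$, and up otherwise. As $D\geq2k$, both $\nu$ and $\nu+\rho$ lie in $\{0,\dots,D\}^n$. Assign to this row the column of the variable $y_{i,\rho,\nu+\rho}$. The assignment is injective, and we let $\Delta$ be the minor given by these columns.

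Consider the entry in row $(i,\beta)$ and in the column assigned to $(i',\beta')$, where $\beta'=i'\nu'+\rho'$. It is a linear combination, with positive coefficients, of the monomials
$$
 y_{i',\rho',\nu_1}\cdots y_{i',\rho',\nu_{i-1}}\qquad\text{with}\qquad \nu_1+\dots+\nu_{i-1}+\nu'+\rho'=\beta.
$$
Let $A$ be a large integer and $\|\cdot\|$ the euclidean norm. Give each variable $y_{i,\rho,\nu}$ the weight $\|\nu+\rho/i\|^2-2Ai$. Give row $(i,\beta)$ the weight $Ai^2-\|\beta\|^2/i$, and the column assigned to $(i',\beta')$ the weight $Ai'^2-2Ai'+\|\beta'/i'\|^2$. The weights of the above monomial, its row and its column add up to
$$
 A(i-i')^2+\sum_{j=1}^{i-1}\Big\|\nu_j+\frac{\rho'}{i'}\Big\|^2+\Big\|\nu'+\frac{\rho'}{i'}\Big\|^2-\frac{\|\beta\|^2}{i}.
$$
For $i\neq i'$ this is positive, since $A$ is large. For $i=i'$ the $i$ vectors $\nu_j+\rho'/i$ and $\nu'+\rho'/i$ have sum $\beta$. By convexity the expression is then non-negative, and it vanishes exactly if $\beta'=\beta$ and all $\nu_j$ equal $\nu'$. Therefore the part of $\Delta$ of least weight is a non-zero multiple of the monomial $\prod_{(i,\beta)}y_{i,\rho,\nu}^{i-1}$. Distinct rows contribute distinct variables, so this monomial has log canonical threshold $1/(k-1)$.

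The log canonical threshold at the origin is lower semicontinuous in families of polynomials, by a theorem of Varchenko \cite[Theorem 3.1]{DK}. Rescaling the variables according to their weights, after clearing denominators, degenerates $\Delta$ to its part of least weight. So $\Delta$ has threshold at least $1/(k-1)$ at the origin. As $\Delta$ is homogeneous, the family $\Delta(\mathbf{y}+\varepsilon\mathbf{y}_0)$ gives the same bound at every complex point $\mathbf{y}_0$. Since $1/k<1/(k-1)$, integrability follows by changing variables along an embedded resolution of $\Delta=0$ over $\Q$, see \cite[\S8.2]{Igusa}.
\end{proof}

The first step of the next proof is a case of \cite[Theorem 1.1]{GHS}.

\begin{Lemma}\label{lem:density}
If $\mathbf{z},\mathbf{z}'\in\Z_2^{rw}$ are independent and Haar distributed, then the distribution of $\Phi_w(\mathbf{z})-\Phi_w(\mathbf{z}')$ has a bounded density.
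\end{Lemma}

\begin{proof}
Append to $\Phi_{w_0}$ the variables whose columns do not occur in $\Delta$. This gives a polynomial self-map $\tilde\Phi$ of $\Z_2^{rw_0}$ with Jacobian determinant $\pm\Delta$. The image of Haar measure under $\tilde\Phi$ has density $h(x)=\sum|\Delta(\mathbf{y})|_2^{-1}$, where $\mathbf{y}$ runs over the points of $\tilde\Phi^{-1}(x)$ with $\Delta(\mathbf{y})\neq0$. The number of these points is bounded by B\'ezout's theorem. So by change of variables
$$
 \int h^{1+1/k}\ll\int|\Delta|_2^{-1/k}<\infty.
$$
By Jensen's inequality, the image of Haar measure under $\Phi_{w_0}$ also has a density in $L^{1+1/k}$. Its Fourier transform is $\hat\mu^{w_0}$, where $\mu$ is the image of Haar measure under $\Psi$. The Hausdorff--Young inequality gives $\sum_\chi|\hat\mu(\chi)|^{(k+1)w_0}<\infty$. The distribution in the statement has Fourier transform $|\hat\mu|^{2w}$, which is summable because $2w\geq(k+1)w_0$.
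\end{proof}

Write $\ee(x)=\exp(2\pi\sqrt{-1}\,x)$. For $\alpha\in(\R/\Z)^{r'}$, let $W_P(\alpha)$ be the average of $\ee(\alpha\cdot\Psi(y))$ over $y\in\{1,\dots,P\}^r$. Put $J(H)=\int|W_{2^H}|^{2s}$, the integral being over $(\R/\Z)^{r'}$. For given $H$, $0\leq a\leq H$ and $\xi\in\Z^r$, let $W_{a,\xi}$ be the average defining $W_{2^H}$, taken only over $y\equiv\xi\bmod 2^a$. Orthogonality and \eqref{eq:invariance} give $\int|W_{a,\xi}|^{2s}=J(H-a)$. Following \cite{Wooley}, we consider the mixed moments
$$
 M(a,b)=\max_{\xi,\eta}\int|W_{a,\xi}|^{2w}|W_{b,\eta}|^{2kw}.
$$

\begin{Lemma}\label{lem:step}
Uniformly for $0\leq a\leq b\leq H/k$ we have
$$
 M(a,b)\ll2^{(a-b)\kappa}J(H-b)^{1-1/k}M(b,kb)^{1/k}.
$$
\end{Lemma}

\begin{proof}
Fix $\xi$ and $\eta$. The power $W_{a,\xi}^w$ is an average over tuples $\mathbf{x}=(x_1,\dots,x_w)$. Let $\Theta(\mathbf{x})$ be the class of $\sum_j\Psi(x_j-\eta)$ in $L/[2^b]L$. Write $W_{a,\xi}^w=\sum_\theta p_\theta G_\theta$, where $p_\theta$ is the proportion of tuples with $\Theta(\mathbf{x})=\theta$ and $G_\theta$ is the average over these tuples.

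The integral of $G_\theta\overline{G_{\theta'}}|W_{b,\eta}|^{2kw}$ is a weighted count of the solutions of
$$
 \Phi_w(\mathbf{x})+\Phi_{kw}(\mathbf{y})=\Phi_w(\mathbf{x}')+\Phi_{kw}(\mathbf{y}')
$$
with $\Theta(\mathbf{x})=\theta$, $\Theta(\mathbf{x}')=\theta'$ and $y_j\equiv y_j'\equiv\eta\bmod2^b$. By \eqref{eq:invariance} we may subtract $\eta$ from every entry. As $\Psi(y_j-\eta)$ and $\Psi(y_j'-\eta)$ lie in $[2^b]L$, there are no solutions unless $\theta=\theta'$. Moreover, $\Theta(\mathbf{x})$ depends only on $\mathbf{x}\bmod2^{kb}$, so $G_\theta$ is an average of products $W_{kb,\zeta_1}\cdots W_{kb,\zeta_w}$. By convexity and H\"older's inequality,
$$
 \int|W_{a,\xi}|^{2w}|W_{b,\eta}|^{2kw}=\sum_\theta p_\theta^2\int|G_\theta|^2|W_{b,\eta}|^{2kw}\leq M(kb,b)\sum_\theta p_\theta^2.
$$
The last sum is the probability that $\Theta(\mathbf{x})=\Theta(\mathbf{x}')$. Substituting $x_j=\xi+2^az_j$ and $x_j'=\xi+2^az_j'$, it equals the probability, for Haar distributed $\mathbf{z},\mathbf{z}'$, that
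$$
 \Phi_w(\mathbf{z})-\Phi_w(\mathbf{z}')\in[2^a]^{-1}U_{\xi-\eta}^{-1}[2^b]\Z_2^{r'}.
$$
This set has volume $2^{(a-b)\kappa}$, so $\sum p_\theta^2\ll2^{(a-b)\kappa}$ by Lemma \ref{lem:density}. Finally,
$$
 |W_{kb,\zeta}|^{2w}|W_{b,\eta}|^{2kw}=\big(|W_{b,\eta}|^{2s}\big)^{1-1/k}\big(|W_{b,\eta}|^{2w}|W_{kb,\zeta}|^{2kw}\big)^{1/k},
$$
so H\"older's inequality gives $M(kb,b)\leq J(H-b)^{1-1/k}M(b,kb)^{1/k}$.
\end{proof}

\begin{Proposition}\label{prop:mean}
For every $\varepsilon>0$ we have $\int|W_P|^{2s}\ll_\varepsilon P^{-\kappa+\varepsilon}$.
\end{Proposition}

\begin{proof}
The number of solutions $P^{2sr}\int|W_P|^{2s}$ increases with $P$, so it suffices to treat $P=2^H$. Let $\Lambda\leq\kappa$ be the infimum of those $\lambda$ for which $J(H)\ll2^{(\lambda-\kappa)H}$, and suppose that $\Lambda>0$. Fix an integer $T$ with $T\Lambda/2\geq\kappa+1$. Let $\lambda>\Lambda$ and put $\tilde M(a,b)=2^{\kappa(H-a)-\lambda H}M(a,b)$. For $a\leq b\leq H/k$, Lemma \ref{lem:step} yields
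$$
 \tilde M(a,b)\ll2^{-\lambda(1-1/k)b}\tilde M(b,kb)^{1/k}.
$$
For $a\leq b\leq H$, H\"older's inequality gives $M(a,b)\leq\max(J(H-a),J(H-b))$, hence $\tilde M(a,b)\ll2^{\kappa b}$. Take $b=\lfloor H/k^T\rfloor$. Applying the first estimate $T$ times and then the second, we get
$$
 \tilde M(0,b)\ll2^{-T\lambda(1-1/k)b}\tilde M(k^{T-1}b,k^Tb)^{1/k^T}\ll2^{-T\lambda b/2+\kappa b}\leq2^{-b}.
$$
Since $W_{2^H}$ is the average of the $W_{b,\eta}$, convexity gives $J(H)\leq M(0,b)$. Thus $\Lambda\leq\lambda-k^{-T}$, a contradiction for $\lambda$ close to $\Lambda$.
\end{proof}

\section{The Hasse principle}\label{sec:Hasse}

Fix $m>2s$. We use Weyl's inequality in the following form, which is the case of $\R/\Z$ and equal side lengths of \cite[Theorem 8.6]{GT}, as proven in the erratum. There is $A=A(r,k)>0$ with this property: Let $g=\sum g_\nu y^\nu$ be a real polynomial in $r$ variables of degree at most $k$, and let $0<\eta<1/2$. If the average of $\ee(g)$ over $\{1,\dots,P\}^r$ has absolute value at least $\eta$, then there is a positive integer $j\leq\eta^{-A}$ such that $jg_\nu$ is within $\eta^{-A}P^{-|\nu|}$ of an integer for every $\nu\neq0$.

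Equip $G=(\Q/\Z)^{r'}\times\R^{r'}$ with the product of counting measure and Lebesgue measure. For $Q\geq2$, let $G(Q)$ consist of those $(a,\beta)$ for which $a$ has order at most $Q$ and $|\beta|_\infty\leq Q$. It has measure $O(Q^{2r'+1})$. Let $\mathfrak{M}(Q)\subseteq(\R/\Z)^{r'}$ be its image under $(a,\beta)\mapsto a+[P]^{-1}\beta$. If $P>2Q^3$, this map is injective on $G(Q)$ and multiplies measures by $P^{-\kappa}$.

Distinct coordinates of $\Psi$ have no monomial in common, and their coefficients divide $k!$. So by Weyl's inequality, $|W_P(\alpha)|\geq\eta$ implies $\alpha\in\mathfrak{M}(k!\,\eta^{-A})$. With $\sigma=1/A$ we obtain
\begin{equation}\label{eq:minor}
 |W_P(\alpha)|\ll Q^{-\sigma}\qquad\text{for }\alpha\notin\mathfrak{M}(Q).
\end{equation}
Let $S(a)$ be the mean of the periodic function $\ee(a\cdot\Psi(y))$ on $\Z^r$, and let $I(\beta)=\int_{[0,1]^r}\ee(\beta\cdot\Psi(y))\,dy$. Splitting $W_P$ into residue classes modulo the order of $a$ and comparing each sum with an integral gives
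\begin{equation}\label{eq:major}
 W_P(a+[P]^{-1}\beta)=S(a)I(\beta)+O(Q^2/P)\qquad\text{for }(a,\beta)\in G(Q).
\end{equation}
Put $B=2r'+4$. For $P\geq Q^B$, the integral of this error term over $G(Q)$ is $O(1/Q)$. As in \cite[Section 6]{BW}, convergence of the singular series and integral follows from the mean value estimate.

\begin{Lemma}\label{lem:convergence}
Both $\sum_a|S(a)|^m$ and $\int|I(\beta)|^m\,d\beta$ are finite.
\end{Lemma}

\begin{proof}
A fixed point of $G\setminus G(Q)$ is mapped outside $\mathfrak{M}(Q)$ for all large $P$. Letting $P\to\infty$ in \eqref{eq:minor} and \eqref{eq:major} shows that $|SI|\ll Q^{-\sigma}$ outside $G(Q)$. For integers $Q$, Proposition \ref{prop:mean} and \eqref{eq:major} with $P=Q^B$ give $\int_{G(Q)}|SI|^{2s}\ll Q^{\sigma/2}$. So the integral of $|SI|^m$ over $G(2Q)\setminus G(Q)$ is $O(Q^{-\sigma/2})$, and its integral over $G$ is finite. The latter is the product of the two positive quantities in the statement.
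\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Hasse}]
For $T\in L$ and $x\in\R^{r'}$ put
$$
 \mathfrak{S}(T)=\sum_aS(a)^m\ee(-a\cdot T),\qquad\mathfrak{J}(x)=\int I(\beta)^m\ee(-\beta\cdot x)\,d\beta.
$$
Take $Q=P^{1/B}$. By \eqref{eq:minor} and Proposition \ref{prop:mean}, the integral of $|W_P|^m$ outside $\mathfrak{M}(Q)$ is $o(P^{-\kappa})$. Together with \eqref{eq:major} and Lemma \ref{lem:convergence} this gives, uniformly in $T$,
\begin{equation}\label{eq:asymptotic}
 P^\kappa\int W_P(\alpha)^m\ee(-\alpha\cdot T)\,d\alpha=\mathfrak{S}(T)\,\mathfrak{J}([P]^{-1}T)+o(1).
\end{equation}
The left-hand side vanishes unless $\Phi_m(\mathbf{y})=T$ has an integral solution.

By the Chinese remainder theorem $\mathfrak{S}=\prod_\ell\mathfrak{S}_\ell$, where $\mathfrak{S}_\ell$ is the sum over those $a$ whose order is a power of $\ell$. By Lemma \ref{lem:convergence} there is $\ell_0$ with $\prod_{\ell>\ell_0}\mathfrak{S}_\ell(T)\geq1/2$ for all $T$. By Fourier inversion, $\mathfrak{S}_\ell$ and $\mathfrak{J}$ are continuous densities for the images under $\Phi_m$ of the uniform measures on $\Z_\ell^{rm}$ and on $(0,1)^{rm}$. By the implicit function theorem, they are positive at the image of any non-singular point of these sets.

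Now let $c$ be as in the theorem. By \eqref{eq:invariance}, we may dilate and translate all $y_j$ and change $c$ accordingly. So we can assume that $c\in L$, that the given $\ell$-adic solutions are integral, and that the real one lies in $(0,P_0)^{rm}$ for an integer $P_0$. Let $\lambda$ be a large prime number, $P=\lambda P_0$ and $T=[\lambda]c$. For $\ell\leq\ell_0$ we have $\mathfrak{S}_\ell(T)=\mathfrak{S}_\ell(c)>0$, as $\lambda$ is an $\ell$-adic unit. Also $\mathfrak{J}([P]^{-1}T)=\mathfrak{J}([P_0]^{-1}c)>0$. So the main term in \eqref{eq:asymptotic} is bounded away from zero, and for large $\lambda$ there is an integral $\mathbf{y}$ with $\Phi_m(\mathbf{y})=T$. Then $\Phi_m(\mathbf{y}/\lambda)=c$.
\end{proof}

\section{Defining integrality by power sums}\label{sec:poly}

We return to $K$, $\mfp$ and $\tau$, and put $e_0=e\,v_\mfp(p)$, so that $v_\mfP(p)\leq e_0$ for all $\mfP\in\mcS_\mfp^\tau(F)$. Given $n\geq1$, choose an integer $M\geq2$ so large that the numbers
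$$
 k=(q-1)M^2\quad\text{and}\quad m=(2k)^{n+3}\quad\text{satisfy}\quad e_0\log_2m<M.
$$
This is possible because $m$ is polynomial in $M$. The following lemma is a variant of the argument of \cite{AK}.

\begin{Lemma}\label{lem:powersums}
Let $\mfP\in\mcS_\mfp^\tau(F)$, $v=v_\mfP$, $\mu\in vF$ and $y_1,\dots,y_m\in F$. If $v(\sum_jy_j^i)\geq i\mu$ for $2\leq i\leq k$, then $v(y_j)\geq\mu$ for all $j$.
\end{Lemma}

\begin{proof}
Suppose not, and divide all $y_j$ by one of least value. Then all $y_j$ are integral, the number $m'$ of units among them is positive, and $v(\sum_jy_j^i)\geq i$ for $2\leq i\leq k$. The polynomial
$$
 E(T)=\big(1-(1-T^{q-1})^M\big)^M\in T^M\Z[T]
$$
has degree $k$, so $v(\sum_jE(y_j))\geq M$. Now $v(E(y)-1)\geq M$ if $v(y)=0$, and $v(E(y))\geq M$ if $v(y)>0$. Hence $v(m')\geq M$, whereas $v(m')\leq e_0\log_2m<M$.
\end{proof}

Let $b_1,\dots,b_m\in\Z[Z_1,\dots,Z_n]$ be the $k^{n+1}$ polynomials
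$$
 \nu_0(1+\nu_1Z_1)\cdots(1+\nu_nZ_n),\qquad\nu\in\{1,\dots,k\}^{n+1},
$$
followed by zeros.

\begin{Lemma}\label{lem:solve}
There is $C\in\mathbb{N}$, depending only on $n$, $k$ and $p$, with the following property. Let $h\in\Z[T]$ be monic of degree $D\geq2k$, and let $\mathbf{b}\in V_D^m$ have entries $b_j(h(X_1),\dots,h(X_n))$. For every $g\in V_D$ there exist $\lambda\in\Z_{(p)}^\times$ and $\mathbf{y}\in(V_D\otimes\Q)^m$ with
\begin{equation}\label{eq:target}
 \Phi_m(\mathbf{y})=\Phi_m(\mathbf{b})+(\lambda p^Cg,0,\dots,0).
\end{equation}
\end{Lemma}

\begin{proof}
Let $1\leq i\leq k$ and $\beta\in\{0,\dots,i-1\}^n$. In the $(i-1)$-th power of the polynomial indexed by $\nu$, the coefficient of $Z^\beta$ is a non-zero constant times $\nu_0^{i-1}\nu_1^{\beta_1}\cdots\nu_n^{\beta_n}$. As $(i,\beta)$ varies, these functions of $\nu$ are linearly independent. So for each $(i,\beta)$ there are $c_1,\dots,c_m\in\Q$ such that, for $1\leq i'\leq k$, the sum $i'\sum_jc_jb_j^{i'-1}$ equals $Z^\beta$ if $i'=i$ and vanishes otherwise. Let $Q_0$ be a common denominator of all these numbers. It depends only on $n$ and $k$.

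The differential of $\Phi_m$ at $\mathbf{b}$ therefore sends $(Q_0c_jz)_j$, for $z\in V_D$, to the element $Q_0h(X_1)^{\beta_1}\cdots h(X_n)^{\beta_n}z$ of the $i$-th summand of $L$. Division with remainder by $h$ in each variable shows that these elements generate $Q_0V_{iD}$. Hence the image of $V_D^m$ under the differential contains $Q_0L$. In particular $\mathbf{b}$ is non-singular.

Let $a=v_p(Q_0)$ and $C=2a+1$. Choose a $\Z_p$-linear map $\iota\colon L\otimes\Z_p\to V_D^m\otimes\Z_p$ whose composition with the differential is multiplication by $p^a$. Then
$$
 \Phi_m(\mathbf{b}+p^{a+1}\iota(z))=\Phi_m(\mathbf{b})+p^C(z+pG(z))
$$
for a polynomial map $G$ over $\Z_p$. By Hensel's lemma, $z\mapsto z+pG(z)$ is a bijection of $L\otimes\Z_p$, and its differential is invertible everywhere. So \eqref{eq:target} has a non-singular solution over $\Q_p$ for every $\lambda\in\Z_{(p)}$.

Take $\ell_0$ from Theorem \ref{thm:Hasse}. By weak approximation, choose $\lambda\in\Z_{(p)}^\times$ sufficiently small in $\R$ and in $\Q_\ell$ for all $\ell\leq\ell_0$ with $\ell\neq p$. The implicit function theorem at $\mathbf{b}$ gives non-singular solutions of \eqref{eq:target} over these fields, so Theorem \ref{thm:Hasse} gives a solution over $\Q$.
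\end{proof}

\begin{Lemma}\label{lem:theta}
For every $n\geq1$ there are $C_n,D_n\in\mathbb{N}$ and an existential $\Lr(K)$-formula $\theta_n(\mathbf{z},u)$ such that for every $F/K$:
\begin{enumerate}
\item If $h\in\Z[T]$ is monic of degree $D\geq D_n$, $g\in V_D$ and $\mathbf{x}\in F^n$, then
$$F\models\theta_n(h(x_1),\dots,h(x_n),p^{C_n}g(\mathbf{x})).$$
\item If $F\models\theta_n(\mathbf{z},u)$ and $\mfP\in\mcS_\mfp^\tau(F)$, then $v_\mfP(u)\geq\sum_{l=1}^n\min(0,v_\mfP(z_l))$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\theta_n(\mathbf{z},u)$ say that there exist $y_1,\dots,y_m\in F$ and $\lambda'\in R_{\mfp,N_0}^\tau(F)$ with
$$
 \sum_jy_j^i=\sum_jb_j(\mathbf{z})^i\quad(2\leq i\leq k)\qquad\text{and}\qquad u=\lambda'\sum_j\big(y_j-b_j(\mathbf{z})\big).
$$
For (1), take $C_n=C$ and $D_n=2k$, evaluate \eqref{eq:target} at $\mathbf{x}$, and put $\lambda'=\lambda^{-1}$. This lies in $R_{\mfp,N_0}^\tau(F)$ by (R2) and (R3). For (2), let $\mu$ be the claimed lower bound. Then $v_\mfP(b_j(\mathbf{z}))\geq\mu$ for all $j$, so $v_\mfP(y_j)\geq\mu$ by Lemma \ref{lem:powersums}, and hence $v_\mfP(u)\geq\mu$.
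\end{proof}

It remains to remove the factor $p^{C_n}$ and to force the elements $h(x_l)$ to be integral, although the degree of $h$ is unbounded.

\begin{proof}[Proof of Proposition \ref{prop:poly}]
Fix an integer $J>e_0\max(C_1,C_n)$. Let $\psi_n(\mathbf{x},u)$ say that there exist $\eta_1,\dots,\eta_n$ such that, with $z_l=\wp(x_l)^J\eta_l$,
$$
 \bigwedge_{l=1}^n\theta_1(z_l,p^{C_1}\eta_l)\ \wedge\ \theta_n(\mathbf{z},p^{C_n}u^J).
$$
For (1), let $u=g(\mathbf{x})$ with $g\in\Z[X_1,\dots,X_n]$. Choose $D\geq\max(D_1,D_n,Jq)$ with $g^J\in V_D$, put $\eta_l=x_l^{D-Jq}$, and apply Lemma \ref{lem:theta}(1) with $h=\wp(T)^JT^{D-Jq}$.

For (2), write $v=v_\mfP$. As $x_l$ is integral, $v(\wp(x_l))\geq1$. If $z_l\neq0$, Lemma \ref{lem:theta}(2) gives
$$
 v(z_l)\geq J+v(\eta_l)>v(p^{C_1}\eta_l)\geq\min(0,v(z_l)).
$$
So all $z_l$ are integral. Applying Lemma \ref{lem:theta}(2) again, $Jv(u)\geq-e_0C_n>-J$, and thus $v(u)\geq0$.
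\end{proof}

\begin{Remark}
Proposition \ref{prop:poly} makes no assumption on $F$. By the proof of Theorem \ref{thm:main}, an arbitrary class of fields therefore has bounded $p$-Pythagoras number as soon as boundedly many values of the Kochen operator suffice in the expressions $a/(1+pb)$. Bounds on the degrees and heights of the polynomials involved then follow automatically.
\end{Remark}

\section{Fields of finite transcendence degree and applications}\label{sec:applications}

From now on $K=\Q$ and $t=p$.

\begin{Corollary}\label{cor:variety}
For every $p$ and $n$ there is a $\Q$-variety $V$, possibly reducible, with $V(\Q_p)=\emptyset$, such that every irreducible $\Q$-variety $W$ of dimension at most $n$ with $W(\Q_p)=\emptyset$ admits a rational map to $V$ over $\Q$.
\end{Corollary}

\begin{proof}
Let $\tau=(1,1)$ and take $N$ from Theorem \ref{thm:main}. By (R2) there is $V$ such that $V(F)\neq\emptyset$ if and only if $p^{-1}\in R_{p,N}^\tau(F)$. In particular $V(\Q_p)=\emptyset$. If $F=\Q(W)$ had a $p$-valuation of $p$-rank $1$, then $W$ would have a point in a $p$-adic closure, hence in the elementarily equivalent field $\Q_p$. So $p^{-1}\in R_p^\tau(F)=R_{p,N}^\tau(F)$.
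\end{proof}

By (R1) and (R2), the condition $\pi_p^\tau\leq N$ is axiomatizable. Extensions of $F$ of a given finite degree are uniformly interpretable in $F$, and $\mcF_n$ is closed under finite extensions. So the bound of Theorem \ref{thm:main} holds in every finite extension of a model of ${\rm Th}(\mcF_n)$, and one formula defines $R_p^\tau$ in all these fields.

\begin{proof}[Proof of Corollary \ref{cor:intro}]
By \cite[Proposition 6.4]{ADF}, the fields that satisfy $\pi_p^\tau\leq N$ and are dense in all closures at elements of $\mcS_p^\tau$ form an elementary class. The same holds for the Pythagoras number and real closures. Apply this for all $p$ and $\tau$ using Theorem \ref{thm:main}, and for the real closures using the finiteness of the Pythagoras number \cite{CTJ,Jannsen}.
\end{proof}

Let $\mathcal{L}_R$ be the language of rings with a predicate for the valuation ring. The next lemma is in the spirit of \cite[Section 8]{Fehm}.

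\begin{Lemma}\label{lem:qf}
Let $\chi(\mathbf{y})$ be a quantifier-free $\mathcal{L}_R$-formula. The set of $\mathbf{b}$ with $(F,\mcO_\mfP)\models\chi(\mathbf{b})$ for all $\mfP\in\mcS_p^\tau(F)$ is $\Lr$-definable, uniformly in the finite extensions $F$ of models of ${\rm Th}(\mcF_n)$.
\end{Lemma}

\begin{proof}
The set $\mcS_p^\tau(F)$ is empty if and only if $p^{-1}\in R_p^\tau(F)$, and the equations in $\chi$ do not depend on $\mfP$. Moreover,
\begin{align*}
 y\notin\mcO_\mfP&\iff p^{-1}(1+py^{e+1})^{-e}\in\mcO_\mfP,\\
 y,z\in\mcO_\mfP&\iff y^{e+1}+pz^{e+1}\in\mcO_\mfP.
\end{align*}
So after a case distinction, the condition says that the value of a fixed rational expression at $\mathbf{b}$ lies in $R_p^\tau(F)$.
\end{proof}

In contrast to \cite[Proposition 5.1]{ADF}, the following result needs no predicate for the holomorphy domain and no assumption on the value groups.

\begin{Theorem}\label{thm:quantify}
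Fix $p$, $\tau$ and $n$. For every $\mathcal{L}_R$-formula $\varphi(\mathbf{x})$ there is an existential $\Lr$-formula $\hat\varphi(\mathbf{x})$ such that for every $F\models{\rm Th}(\mcF_n)$ and every tuple $\mathbf{a}$ from $F$ the following are equivalent:
\begin{enumerate}
\item $F\models\hat\varphi(\mathbf{a})$.
\item $\varphi(\mathbf{a})$ holds in every $p$-adically closed extension of $F$ of type at most $\tau$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Fix $\tau'\leq\tau$. The theory of $p$-adically closed fields of type $\tau'$ is model complete, and relatively algebraically closed subfields of its models are elementary substructures \cite[Theorems 3.4 and 5.1]{PR}. Among $p$-valued fields of type at most $\tau'$, having type exactly $\tau'$ is an existential condition \cite[Lemma 4.2]{ADF}. So there is a quantifier-free $\chi(\mathbf{x},\mathbf{y})$ such that a $p$-adically closed field of type at most $\tau'$ satisfies $\exists\mathbf{y}\,\chi(\mathbf{a},\mathbf{y})$ if and only if it has type $\tau'$ and satisfies $\neg\varphi(\mathbf{a})$. A witness can be chosen algebraic over $\Q(\mathbf{a})$, and by compactness of degree at most some fixed $d'$.

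Thus $\varphi(\mathbf{a})$ fails in a $p$-adically closed extension of type $\tau'$ if and only if there are an extension $E/F$ of degree at most $d'$, a tuple $\mathbf{b}$ from $E$ and $\mfP\in\mcS_p^{\tau'}(E)$ with $(E,\mcO_\mfP)\models\chi(\mathbf{a},\mathbf{b})$. By Lemma \ref{lem:qf} this is a first-order condition on $\mathbf{a}$. Taking all $\tau'\leq\tau$ together, (2) is defined by one formula in all models of ${\rm Th}(\mcF_n)$. As (2) is preserved under extensions of $F$, the \L o\'s--Tarski theorem allows us to choose this formula existential.
\end{proof}

We turn to Theorem \ref{thm:stages}. Let $v$ be a $p$-valuation on $F$ with value group $\Gamma$, and let $\langle\alpha\rangle$ denote the convex subgroup generated by $\alpha\in\Gamma$. For positive $\alpha,\beta\in\Gamma$ we write $\alpha\to\beta$ if
\begin{enumerate}
\item[(i)] for every $h\in F[X]$ whose coefficients have value at least $\alpha$, there is $x\in\mcO_v$ with $v(x-h(x))\geq\beta$, and
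\item[(ii)] $\langle\beta\rangle\subseteq k\Gamma+\langle\alpha\rangle$ for every $k\in\mathbb{N}$.
\end{enumerate}
If $\beta\leq J\alpha$ with $J\in\mathbb{N}$, then $\alpha\to\beta$: in (i), take for $x$ the image of $0$ under the $J$-th iterate of $h$. We also record a consequence of Taylor's formula, valid in any valuation ring $\mcO$. If $g\in\mcO[X]$, $x_0\in\mcO$, $g'(x_0)\in\mcO^\times$ and $b=g(x_0)/g'(x_0)\neq0$, then
\begin{equation}\label{eq:Taylor}
 g(x_0+b(X-1))=g(x_0)\,(X-h_1(X))\qquad\text{with }h_1\in b\,\mcO[X].
\end{equation}
Applied to $g=X-h$, this shows that the relation $\to$ is transitive.

\begin{Lemma}\label{lem:chain}
If $F\models{\rm Th}(\mcF_n)$ and $\alpha_0,\dots,\alpha_{n+1}\in\Gamma$ are positive, then $\alpha_i\to\alpha_{i+1}$ for some $i$.
\end{Lemma}

\begin{proof}
Let $\tau$ be the type of $v$ and let $k_0,\dots,k_n\in\mathbb{N}$. Given $a_0,\dots,a_{n+1},c_0,\dots,c_n\in F^\times$ and $h_0,\dots,h_n\in F[X]$, let $S$ be the set of $\mfP\in\mcS_p^\tau(F)$ such that for all $i$
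$$
 v_\mfP(a_i)>0,\qquad h_i\in a_i\mcO_\mfP[X],\qquad0\leq v_\mfP(c_i)\leq v_\mfP(a_{i+1}).
$$
We claim that there are $x_i\in F$ and $z_i\in F^\times$ such that each $\mfP\in S$ satisfies, for some $i\leq n$,
$$
 x_i\in\mcO_\mfP,\qquad v_\mfP(x_i-h_i(x_i))\geq v_\mfP(a_{i+1}),\qquad|v_\mfP(c_i)-k_iv_\mfP(z_i)|\leq k_iv_\mfP(a_i).
$$
For $h_i$ of bounded degree this is a first-order statement by Lemma \ref{lem:qf}, so to prove it we may assume that $F\in\mcF_n$ and $S\neq\emptyset$. All value groups then have rank at most $n+1$. So for each $\mfP\in S$ there are $i$ and $J\in\mathbb{N}$ with $v_\mfP(a_{i+1})\leq Jv_\mfP(a_i)$. As $S$ is closed in the compact space $\mcS_p^\tau(F)$ \cite[Lemma 4.1]{ADF}, one $J$ works for all $\mfP\in S$. Let $x_i$ be the image of $0$ under the $J$-th iterate of $h_i$.

The group of functions $\mfP\mapsto v_\mfP(y)$, for $y\in F^\times$, is closed under minima and hence under maxima. Indeed, the homogenizations of $1+X\wp(X)$ and $1+\wp(X)$ have no non-trivial zeros over $\mathbb{F}_q$, so their quotient at $(y,y')$ has value $\min(v_\mfP(y),v_\mfP(y'))$. We can therefore choose $z_i$ such that for all $\mfP\in S$
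$$
 v_\mfP(z_i)=\sum_{j=0}^J\min\Big(\max\big(v_\mfP(c_i)-jk_iv_\mfP(a_i),0\big),v_\mfP(a_i)\Big).
$$
If $v_\mfP(c_i)$ lies between $jk_iv_\mfP(a_i)$ and $(j+1)k_iv_\mfP(a_i)$ with $0\leq j\leq J$, then so does $k_iv_\mfP(z_i)$. This proves the claim.

Suppose now that $\alpha_i\to\alpha_{i+1}$ fails for every $i$, and choose $a_i$ with $v(a_i)=\alpha_i$. For each $i$, either some $h_i$ violates (i), or there are $k_i$ and $c_i$ with $0\leq v(c_i)\leq\alpha_{i+1}$ and $v(c_i)\notin k_i\Gamma+\langle\alpha_i\rangle$. Complete the data by $c_i=k_i=1$ in the first case and by $h_i=0$ in the second. Then $v\in S$, and we contradict the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stages}]
For $\alpha>0$, the set $\Gamma(\alpha)=\{0\}\cup\{\pm\beta:\alpha\to\beta\}$ is a convex subgroup containing $\alpha$, and $\alpha\to\beta$ implies $\Gamma(\beta)\subseteq\Gamma(\alpha)$. By Lemma \ref{lem:chain} there are at most $n+1$ such groups, say $\Gamma_0\subsetneq\dots\subsetneq\Gamma_j=\Gamma$. Put $\Gamma_{-1}=0$. Then $\Gamma(\alpha)=\Gamma_i$ for every positive $\alpha\in\Gamma_i\setminus\Gamma_{i-1}$. Let $F_i$ be the residue field of the coarsening of $v$ with value group $\Gamma/\Gamma_i$, and let $v_i$ be the induced valuation on $F_i$ with value group $\Gamma_i/\Gamma_{i-1}$.

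By Ershov's criterion \cite[Lemma 3.1]{ADF}, $(F_i,v_i)$ is dense in its henselization if every $g\in\mcO_{v_i}[X]$ with a simple zero in the residue field takes values arbitrarily close to $0$ on $F_i$. By \eqref{eq:Taylor} it suffices to treat $g=X-\bar h$, where $\bar h$ has coefficients in the maximal ideal of $\mcO_{v_i}$. Lift $\bar h$ to $h\in F[X]$. The coefficients of $h$ have value at least some positive $\alpha\in\Gamma_i\setminus\Gamma_{i-1}$. As $\alpha\to\beta$ for all positive $\beta\in\Gamma_i$, the residues of the elements provided by (i) are as required.

Finally, $\Gamma_0=\Gamma(1)$, so (ii) gives $\Gamma_0=k\Gamma_0+\Z$ for all $k$. Thus $\Gamma_0$ is a $\Z$-group, and the henselization of the $p$-valued field $(F_0,v_0)$ is its $p$-adic closure.
\end{proof}

\end{document}
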